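\documentclass[12pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title{The harmonic Brunn--Minkowski inequality}
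\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 52A40; Secondary 52A20, 52A39.}
\keywords{Brunn--Minkowski inequality, harmonic mean, negative exponent, equality case, cone volume measure}

\begin{document}
\begin{abstract}
For convex bodies $K,L\subset\R^n$ with centroid at the origin, we prove that $V(K+L)V(K:L)\ge V(K)V(L)$, where $K:L$ is the Wulff shape of $h_Kh_L/(h_K+h_L)$, and we determine all equality cases. This strengthens the logarithmic Brunn--Minkowski inequality and gives sharp $L_p$ Brunn--Minkowski inequalities for $-1\le p<0$ in every dimension. As an application, we find all convex bodies whose cone volume measure equals that of a given centered body.
\end{abstract}
\maketitle

\section{Introduction}

In multiplicative form, the Brunn--Minkowski inequality says that
\[
 V((1-\lambda)K+\lambda L)\ge V(K)^{1-\lambda}V(L)^\lambda
\]
for convex bodies $K,L\subset\R^n$ and $0<\lambda<1$; see \cite{Schneider}. The body on the left is obtained by taking an arithmetic mean of the support functions $h_K$ and $h_L$. Other means can be used through the Wulff shape
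\[
 [g]=\{x\in\R^n:\langle x,u\rangle\le g(u)\text{ for all }u\in\Sph\}
\]
of a positive continuous function $g$. If the origin is interior to $K$ and $L$, put
\[
 (1-\lambda)\cdot K+_p\lambda\cdot L=\bigl[((1-\lambda)h_K^p+\lambda h_L^p)^{1/p}\bigr],
\]
with the geometric mean when $p=0$. Firey \cite{Firey} treated $p\ge1$. B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} conjectured, and proved in the plane, the logarithmic Brunn--Minkowski inequality
\begin{equation}\label{eq:logbm}
 V((1-\lambda)\cdot K+_0\lambda\cdot L)\ge V(K)^{1-\lambda}V(L)^\lambda
\end{equation}
for origin-symmetric bodies.

In higher dimensions, \eqref{eq:logbm} was first obtained under additional symmetries: for unconditional bodies \cite{Saroglou15}, under $n$ reflections \cite{BK}, and, by Lu \cite{Lu}, under $n-2$ reflections. A local theory was developed in \cite{KM,CHLL,Putterman}. A recent OpenAI preprint \cite{OpenAI} proves \eqref{eq:logbm} for all origin-symmetric bodies. Liu, Sun and Xiong \cite{LSX} extended it, with equality cases, to \emph{centered} bodies, meaning those with centroid at the origin. Liu, Lu, Sun and Yang \cite{LLSY} then proved Dar's conjecture, which relates $V(K+L)$ to $V(K\cap L)$. In the plane, Xi \cite{Xi} had derived both conjectures from inequalities for $L_p$ combinations with $p\le0$.

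For $p<0$ the right side of \eqref{eq:logbm} is too large, as parallel boxes show. We prove that, down to $p=-1$, the loss never exceeds the gain at the exponent $-p$. The basic case is the harmonic mean. Write
\[
 K:L=\Bigl[\frac{h_Kh_L}{h_K+h_L}\Bigr].
\]
Throughout, $n\ge2$.

\begin{theorem}\label{thm:main}
If $K,L\subset\R^n$ are centered convex bodies, then
\begin{equation}\label{eq:main}
 V(K+L)\,V(K:L)\ge V(K)V(L).
\end{equation}
Equality holds exactly when
\begin{equation}\label{eq:split}
 \R^n=F_1\oplus\cdots\oplus F_m,\qquad K=\sum_{j=1}^mK_j,\qquad L=\sum_{j=1}^mc_jK_j
\end{equation}
for some nonzero subspaces $F_j$, convex bodies $K_j$ in $F_j$, and numbers $c_j>0$.
\end{theorem}

The class of centered bodies is not closed under these operations. Following \cite{LSX}, we therefore use
\[
 \Psi(K)=\min_{\xi\in\R^n}\int_Ke^{\langle\xi,x\rangle}\dd x,
\]
which satisfies $\Psi(K)\le V(K)$, with equality precisely for centered $K$.

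\begin{theorem}\label{thm:psi}
If the origin is interior to the convex bodies $K,L\subset\R^n$, then
\begin{equation}\label{eq:psi}
 \Psi(K+L)\,\Psi(K:L)\ge\Psi(K)\Psi(L),
\end{equation}
with equality exactly when \eqref{eq:split} holds.
\end{theorem}

\begin{remark}
Iterating arithmetic and harmonic means produces the geometric mean, so \eqref{eq:psi} implies \eqref{eq:logbm} for centered bodies (Lemma~\ref{lem:concave}). The proof of \eqref{eq:psi} does not use \eqref{eq:logbm}. Since $K:L\subset K\cap L$, Theorem~\ref{thm:main} also strengthens the inequality $V(K+L)V(K\cap L)\ge V(K)V(L)$, due to Rogers and Shephard for symmetric bodies and to Milman, Nakamura and Tsuji \cite{MNT} for centered ones.
\end{remark}

\begin{theorem}\label{thm:lp}
Let $K,L\subset\R^n$ be centered convex bodies, $0<\lambda<1$ and $0<p\le1$. Then
\begin{equation}\label{eq:pair}
 V((1-\lambda)\cdot K+_{-p}\lambda\cdot L)\;V(\lambda\cdot K+_p(1-\lambda)\cdot L)\ge V(K)V(L).
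\end{equation}
Moreover, factor the relative Steiner polynomial as $V(K+sL)=V(K)\prod_{j=1}^n(1+sr_j)$, where $r_j\in\mathbb C\setminus(-\infty,0]$. Then, with principal powers,
\begin{equation}\label{eq:roots}
 V((1-\lambda)\cdot K+_{-p}\lambda\cdot L)\ge V(K)\prod_{j=1}^n\bigl|1-\lambda+\lambda r_j^{-p}\bigr|^{-1/p}.
\end{equation}
In each inequality, equality holds exactly when \eqref{eq:split} holds.
\end{theorem}

For parallel boxes the $r_j$ are the ratios of the sides. Thus \eqref{eq:roots} says that every pair does at least as well as a formal pair of boxes with the same mixed volumes. As $p\to0$, its right side tends to that of \eqref{eq:logbm}. The range of $p$ in \eqref{eq:pair} is optimal (Remark~\ref{rem:sharp}).

\begin{corollary}\label{cor:measure}
For origin-symmetric $K$ and $L$, inequality \eqref{eq:pair} remains true when $V$ is replaced by any measure with an even log-concave density.
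\end{corollary}

Let $S_K$ be the surface area measure of $K$, and let $\dd V_K=\frac1nh_K\dd S_K$ be its cone volume measure. The first variation of \eqref{eq:main} is an inequality whose planar form goes back to Gage \cite{Gage}.

\begin{corollary}\label{cor:gage}
If $K,L\subset\R^n$ are centered convex bodies, then
\begin{equation}\label{eq:gage}
 \frac1{V(L)}\int_{\Sph}\frac{h_L}{h_K}\dd V_L\le\frac1{V(K)}\int_{\Sph}\frac{h_L}{h_K}\dd V_K.
\end{equation}
\end{corollary}

The uniqueness theorems of \cite{Lu,LSX} compare two bodies that are both symmetric or both centered. With \eqref{eq:gage}, the hypothesis on the second body can be removed.

\begin{theorem}\label{thm:unique}
Let $0\le p<1$, and let $L\subset\R^n$ be a convex body containing the origin, possibly on its boundary.
\begin{enumerate}
\item[(i)] Suppose that $h_L^{1-p}\dd S_L=h_K^{1-p}\dd S_K$ for a centered convex body $K$. If $p>0$, then $L=K$. If $p=0$, then \eqref{eq:split} holds with $\prod_jc_j^{\dim F_j}=1$.
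\item[(ii)] If the measure $h_L^{1-p}\dd S_L$ is even, then $L$ is origin-symmetric.
\end{enumerate}
\end{theorem}

When $K$ is a ball and $L$ is smooth and strictly convex, (i) is contained in the theorem of Brendle, Choi and Daskalopoulos \cite{BCD} on self-similar solutions of Gauss curvature flows.

We prove \eqref{eq:psi} in an entropic form, by perturbing a nearly extremal pair of measures. From \cite{LLSY} we take the idea of combining a variational argument with a matrix estimate, as well as the estimate itself (Lemma~\ref{lem:field}), which builds on the moment-map calculation of \cite{OpenAI}. Our perturbation is one step of Eldan's stochastic localization \cite{Eldan}. The main difficulty is that the covariance matrices attached to $K$, $L$ and $K:L$ need not be simultaneously diagonalizable. We constrain the last of them by a matrix mean of the first two, and use the slack in this constraint to define a second family of perturbations. The errors from the two families cancel exactly.

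Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:boundary} establishes a boundary estimate. The inequality is proved in Section~\ref{sec:proof} and its equality cases in Section~\ref{sec:equality}. Section~\ref{sec:cors} derives the remaining statements.

\section{Preliminaries}\label{sec:pre}

Our reference for convex bodies is \cite{Schneider}. The unit ball is $B^n$. Integrals over the boundary of a convex body are taken with respect to $\mathcal H^{n-1}$, and $\nu$ is the outer unit normal. For a symmetric matrix $Q$ we write $Q[z]=\langle Qz,z\rangle$, and $\preceq$ is the order of quadratic forms.

If $C=[g]$, then $h_C=g$ on $\supp S_C$, and $C$ is the intersection of its supporting halfspaces with normals in $\supp S_C$. We need the weighted form of Aleksandrov's lemma. If $g_\eps=g+\eps\dot g+o(\eps)$ in $C(\Sph)$ and $f$ is continuous, then
\begin{equation}\label{eq:aleks}
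 \int_{[g_\eps]}f=\int_Cf+\eps\int_{\partial C}f\,\dot g(\nu)+o(\eps).
\end{equation}
Indeed, the gauge of $[g_\eps]$ is $\max_u\langle x,u\rangle/g_\eps(u)$. For $\eps=0$ and a regular point $x\in\partial C$, the only maximizer is $\nu(x)$, so the derivative of the gauge is $-\dot g(\nu)/g(\nu)$. Integration in polar coordinates gives \eqref{eq:aleks}.

The geometric mean $A\#B=A^{1/2}(A^{-1/2}BA^{-1/2})^{1/2}A^{1/2}$ and the parallel sum $(A^{-1}+B^{-1})^{-1}$ of positive definite matrices are monotone, jointly concave, and commute with congruences \cite{Ando}. Hence the same is true of
\[
 \fs(A,B)=A+B+2A\#B,\qquad \fm(A,B)=\bigl(A^{-1}+B^{-1}+2(A\#B)^{-1}\bigr)^{-1}.
\]
Given $A$ and $B$, simultaneous diagonalization and scaling provide \emph{normal coordinates}, in which
\begin{equation}\label{eq:normal}
 A=\Theta^{-2},\qquad B=(I-\Theta)^{-2},\qquad \Theta=\diag(\theta_1,\dots,\theta_n),\quad 0<\theta_i<1.
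\end{equation}
Put $W=\Theta(I-\Theta)=\diag(w_1,\dots,w_n)$. In these coordinates $A\#B=W^{-1}$, $\fs=W^{-2}$ and $\fm=I$. Consequently, in any coordinates,
\begin{equation}\label{eq:det}
 \det\fs\,\det\fm=\det A\,\det B,\qquad \fm\preceq A\#B.
\end{equation}

For a probability measure or random vector with density $f$, let $\ent=-\int f\log f$. On measures carried by a fixed compact set, $\ent$ is weakly upper semicontinuous, with value $-\infty$ when there is no density. The quantity
\[
 d(X)=\tfrac12\log\det(2\pi e\Cov X)-\ent(X)\ge0
\]
is the relative entropy of $X$ with respect to the Gaussian vector with the same mean and covariance. It is affine invariant. Relative entropy is additive on products and does not increase under maps, so
\begin{equation}\label{eq:dpi}
 d(X+Y)\le d(X)+d(Y)\qquad\text{for independent }X,Y.
\end{equation}

Let $C$ be a convex body with the origin in its interior. If $\xi$ attains the minimum defining $\Psi(C)$, then the probability density $e^{\langle\xi,x\rangle}\mathbf1_C/\Psi(C)$ has mean zero and entropy $\log\Psi(C)$. The functional $\Psi$ is continuous and strictly increasing, and $\Psi(TC)=|\det T|\Psi(C)$ for $T\in GL(n)$. For positive definite $\Sigma$, define
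\begin{equation}\label{eq:H}
 H(C,\Sigma)=\inf_{\xi\in\R^n,\ Q\succeq0}\Bigl\{\log\int_Ce^{\langle\xi,z\rangle-Q[z]/2}\dd z+\frac12\tr(Q\Sigma)\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:H}
The function $H$ is continuous. If $Z$ takes values in $C$, $\E Z=0$ and $\Cov Z\preceq\Sigma$, then
\begin{equation}\label{eq:gibbs}
 \ent(Z)\le H(C,\Sigma)\le\log\Psi(C).
\end{equation}
The infimum in \eqref{eq:H} is attained. For a minimizer $(\xi,Q)$, the probability density $\rho$ on $C$ proportional to $e^{\langle\xi,z\rangle-Q[z]/2}$ has mean zero, and its covariance $\Gamma$ satisfies
\begin{equation}\label{eq:kkt}
 \Gamma\preceq\Sigma,\qquad Q(\Sigma-\Gamma)=0,\qquad \int_{\partial C}z\nu^T\rho=I-\Gamma Q.
\end{equation}
\end{lemma}
\begin{proof}
Continuity follows from monotonicity in both arguments and $H(tC,t^2\Sigma)=H(C,\Sigma)+n\log t$. The first inequality in \eqref{eq:gibbs} is Jensen's, and the second is the choice $Q=0$.

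Restrict the integral to the ball of radius $t/2$ about $t\xi/|\xi|$, with $t$ small. This bounds the expression in braces below by $c(|\xi|+\tr Q)-c'$ with $c>0$, so a minimizer exists. The gradient in $\xi$ is the mean of $\rho$, which therefore vanishes. The gradient in $Q$ is then $\frac12(\Sigma-\Gamma)$. It must be positive semidefinite and orthogonal to $Q$, which gives the first two relations in \eqref{eq:kkt}. The third is the divergence theorem.
\end{proof}

Finally, we need moment maps. They are due to Cordero-Erausquin and Klartag \cite{CEK}. The version below is \cite[Proposition 3.2]{LLSY}.

\begin{theorem}\label{thm:moment}
Let $e^{-U}\dd x$ be a probability measure on $\R^n$ with mean zero, where $U$ is smooth and $c_1I\preceq D^2U\preceq c_2I$ with $c_1>0$. There is a smooth function $\phi$ with $c_2^{-1}I\preceq D^2\phi\preceq c_1^{-1}I$ such that $\nabla\phi$ pushes $e^{-\phi}\dd z$ forward to $e^{-U}\dd x$.
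\end{theorem}

\section{A boundary estimate}\label{sec:boundary}

Let $U$ and $\phi$ be as in Theorem~\ref{thm:moment}. Write $\E$ for integration against $e^{-U}$ and $\Gamma$ for the covariance. Let $\psi$ be the Legendre transform of $\phi$, and put
\[
 G=D^2\psi,\qquad \tau=G^{-1},\qquad \delta_j=\partial_jU-\partial_j.
\]
In this section repeated coordinate indices are summed, and $(\delta F)_i=\delta_jF_{ij}$ for a matrix field $F$. Integration by parts against $e^{-\phi}$ gives $\E[xf]=\E[\tau\nabla f]$, that is, $\delta\tau=x$ \cite{Fathi}.

The next lemma, and the identity \eqref{eq:energy} behind it, come from \cite[Section 3]{LLSY}. We include a proof.

\begin{lemma}\label{lem:field}
Let $T$ be a matrix such that $T\Gamma$ is symmetric. There is a symmetric matrix field $F\in L^2(e^{-U})$ such that
\begin{equation}\label{eq:field}
 \E[F_{ij}\partial_jw_i]=\E\langle w,Tx\rangle\quad\text{for all }w\in W^{1,2}(e^{-U};\R^n),
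\end{equation}
and $\E\tr(D^2U\,FGF)\le\tr T^2$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ and $\|\cdot\|_1$ be the norms of the weighted spaces $L^2$ and $W^{1,2}$, in which $C_c^\infty$ is dense. The constants $c,C$ may depend on $U$.

\emph{Step 1: basic estimates.} From $\E[|\nabla U|^2f^2]=\E[f^2\Delta U+2f\langle\nabla U,\nabla f\rangle]$ we get $\|(1+|x|)f\|\le C\|f\|_1$. So $\delta_j:W^{1,2}\to L^2$ is bounded, and the embedding $W^{1,2}\subset L^2$ is compact. For a vector field $v$, two integrations by parts give
\[
 2\|\sym Dv\|^2=\|Dv\|^2+\|\delta_jv_j\|^2-\E\,D^2U[v].
\]
Hence
\begin{equation}\label{eq:korn}
 \|v\|_1\le C(\|\sym Dv\|+\|v\|).
\end{equation}
By compactness, the last term may be dropped when $v$ is orthogonal to the kernel of $\sym D$. This kernel consists of the affine fields with antisymmetric linear part.

Differentiating $\delta\tau=x$ gives $\delta_j\partial_k\tau_{ij}=(I-\tau D^2U)_{ik}$. Multiply by $f^2\tau_{ki}$, with $f\in C_c^\infty$, and integrate. Since
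\[
 \partial_k\tau_{ij}\,\partial_j\tau_{ki}=(\tau^2)_{ad}\,\tau_{bj}\,\tau_{kl}\,\psi_{abk}\psi_{djl}\ge c|D^3\psi|^2,
\]
we obtain $\|fD^3\psi\|\le C\|f\|_1$. So multiplication by an entry of $G$ or $\tau$ is bounded on $W^{1,2}$.

\emph{Step 2: an identity.} For a smooth vector field $v$, put
\[
 \Lambda=\sym Dv,\quad P=\tau\Lambda,\quad F=\tau\Lambda\tau,\quad Y=\delta F,
\]
and $(J_i)_{jk}=\frac12(\partial_jP_{ik}+\partial_kP_{ij})$. We have
\begin{equation}\label{eq:second}
 \partial_j\Lambda_{ik}+\partial_k\Lambda_{ij}=\partial_i\Lambda_{jk}+\partial_{jk}v_i.
\end{equation}
Substitute $\Lambda=GP$ on the left and $\Lambda=GFG$ on the right. The terms containing $D^3\psi$ cancel, leaving
\[
 \partial_iF=2G_{il}\,\tau J_l\tau-\tau(D^2v_i)\tau.
\]
Let $\mathcal Af=\langle x,\nabla f\rangle-\tr(\tau D^2f)-f$. This operator is symmetric and annihilates linear functions. Using $\delta\tau=x$ and the full symmetry of $\tau_{bj}\partial_j\tau_{ia}$ in $i,a,b$, one finds $\delta(\tau(D^2f)\tau)=\tau\nabla\mathcal Af$. Therefore
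\[
 \partial_iY=2\delta(G_{il}\,\tau J_l\tau)-\tau\nabla\mathcal Av_i+F(D^2U)e_i.
\]
If $v$ has compact support, multiply the $j$th component by $P_{ij}$ and integrate by parts. As $P\tau=F$, the result is
\begin{equation}\label{eq:energy}
 \E\tr(D^2U\,FGF)+2\E[G_{il}\tr(J_i\tau J_l\tau)]=\E[Y_j(\delta_iP_{ij}+\mathcal Av_j)].
\end{equation}
By \eqref{eq:korn} for the rows of $P$, the left side is at least $c\|P\|_1^2$. By \eqref{eq:second} and Step 1, the right side is at most $C\|Y\|(\|P\|_1+\|v\|_1)$. Thus, for compactly supported $v$,
\begin{equation}\label{eq:apriori}
 \|\delta_iP_{ij}+\mathcal Av_j\|\le C(\|P\|_1+\|v\|_1)\le C(\|Y\|+\|v\|_1).
\end{equation}

\emph{Step 3: construction of $F$.} The field $Tx$ is orthogonal to the kernel of $\sym D$, because $\E x=0$ and $T\Gamma$ is symmetric. By Step 1 and the Lax--Milgram theorem, there is $v\in W^{1,2}$ such that $F=\tau(\sym Dv)\tau$ satisfies \eqref{eq:field}. This is a strongly elliptic system with smooth coefficients, so $v$ is smooth.

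Take $\chi\in C_c^\infty$ equal to $1$ near the origin, and let $\chi_R(x)=\chi(x/R)$ and $v^R=\chi_Rv$. Then $v^R\to v$ in $W^{1,2}$, and by Step 1
\[
 Y^R=\chi_RTx-F\nabla\chi_R+\delta\bigl(\tau\sym(v\otimes\nabla\chi_R)\tau\bigr)\longrightarrow Tx\quad\text{in }L^2.
\]
Apply \eqref{eq:energy} to $v^R$. By \eqref{eq:apriori}, replacing $Y^R$ by $Tx$ changes the right side by $o(1)$, and turns it into $\tr(T\,\E P^R)$. In the limit,
\[
 \E\tr(D^2U\,FGF)\le\tr(T\,\E[FG]).
\]
Finally, \eqref{eq:field} with $w=(\partial_j\psi)e_i$ gives $\E[FG]=T\,\E[x\nabla\psi^T]=T\,\E[\tau G]=T$.
\end{proof}

\begin{proposition}\label{prop:boundary}
Let $\rho$ be a probability density on a convex body $C$, proportional to $e^{\langle\xi,z\rangle-Q[z]/2}$ with $Q\succeq0$. Suppose that it has mean zero and covariance $\Gamma$. For every symmetric matrix $\Omega$ and every $\omega\in C(\Sph)$,
\begin{equation}\label{eq:boundary}
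 \int_{\partial C}\bigl(2\omega(\nu)\langle\Gamma\Omega z,\nu\rangle-\omega(\nu)^2\langle z,\nu\rangle\bigr)\rho\le\tr\bigl((\Gamma-\Gamma Q\Gamma)\Omega\Gamma\Omega\bigr).
\end{equation}
\end{proposition}
\begin{proof}
First let $U$ be as in Theorem~\ref{thm:moment}, and suppose that $D^2U\succeq Q+\sum_\alpha D^2U_\alpha$ for finitely many smooth convex functions $U_\alpha$. Take $F$ from Lemma~\ref{lem:field} with $T=\Gamma\Omega$, where $\Gamma$ is for the moment the covariance of $e^{-U}$. For real numbers $\omega_\alpha$ we have $(F-\omega_\alpha\tau)G(F-\omega_\alpha\tau)\succeq0$, so
\[
 \E\langle\nabla U_\alpha,2\omega_\alpha Tx-\omega_\alpha^2x\rangle
 =\E\tr\bigl(D^2U_\alpha(2\omega_\alpha F-\omega_\alpha^2\tau)\bigr)
 \le\E\tr(D^2U_\alpha\,FGF).
\]
Also $\E F=T\Gamma$ and $\E\tau=\Gamma$, so expanding $\E[(F-T\tau)G(F-T\tau)^T]\succeq0$ gives $\E[FGF]\succeq T\Gamma T^T$. Summing over $\alpha$,
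\begin{equation}\label{eq:soft}
 \sum_\alpha\E\langle\nabla U_\alpha,2\omega_\alpha Tx-\omega_\alpha^2x\rangle\le\tr T^2-\tr(QT\Gamma T^T).
\end{equation}
The right side has the form of that in \eqref{eq:boundary}. By translation, \eqref{eq:soft} holds for any mean if $x$ is replaced by $x-\E x$. We prove \eqref{eq:boundary} in the corresponding form, so no centering is needed in the approximations.

Suppose that $C$ is a polytope with facets $C_\alpha$ and normals $\nu_\alpha$. Fix a smooth convex function $\beta$ with $\beta=0$ on $(-\infty,0]$ and $\beta'=1$ on $[1,\infty)$. Put $\omega_\alpha=\omega(\nu_\alpha)$ and
\begin{gather*}
 U_\alpha(x)=\beta\bigl(k(\langle x,\nu_\alpha\rangle-h_C(\nu_\alpha))\bigr),\\
 U=\sum_\alpha U_\alpha+\tfrac12(Q+k^{-1}I)[x]-\langle\xi,x\rangle+\mathrm{const}.
\end{gather*}
As $k\to\infty$, $e^{-U}\to\rho\mathbf1_C$ with a common exponentially decaying majorant. Since $k\beta'(kt)e^{-\beta(kt)}$ is an approximate identity on $\R$, we have $\E[f\nabla U_\alpha]\to\nu_\alpha\int_{C_\alpha}f\rho$ for affine $f$. So \eqref{eq:soft} gives the claim for polytopes. The general case follows because $\int_{\partial C}f(z,\nu)$ is continuous in $C$ for continuous $f$, by the weak continuity of support measures \cite[Theorem 4.2.1]{Schneider}.
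\end{proof}

\section{Proof of the harmonic Brunn--Minkowski inequality}\label{sec:proof}

We first bound second differences of $H$.

\begin{lemma}\label{lem:second}
Let $g_\eps=g+\eps\dot g+\frac12\eps^2\ddot g+o(\eps^2)$ in $C(\Sph)$, with $g>0$. Put $C_\eps=[g_\eps]$ and $C=[g]$. Let $\Sigma$ and $\Sigma_\eps$ be positive definite, with $\Sigma_\eps+\Sigma_{-\eps}\preceq2(\Sigma-\eps^2R)$ for a symmetric matrix $R$. Take $Q,\rho,\Gamma$ from Lemma~\ref{lem:H} for $(C,\Sigma)$. Then, for every $\zeta\in\R^n$,
\begin{multline*}
 \limsup_{\eps\to0}\frac{H(C_\eps,\Sigma_\eps)+H(C_{-\eps},\Sigma_{-\eps})-2H(C,\Sigma)}{\eps^2}\\
 \le-\tr(QR)+(\Gamma-\Gamma Q\Gamma)[\zeta]+\int_{\partial C}\bigl(2\langle\zeta,z\rangle\dot g(\nu)+\ddot g(\nu)\bigr)\rho.
\end{multline*}
\end{lemma}
\begin{proof}
Extend $\rho$ to $\R^n$ by the same formula, and let $c=\int_{\partial C}z\,\dot g(\nu)\rho$. By \eqref{eq:aleks}, the barycenter of $\rho$ on $C_\eps$ is $\eps c+o(\eps)$, while its covariance tends to $\Gamma$. Hence, for fixed $a\in\R^n$,
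\begin{align*}
 I_\eps(a)&:=\log\int_{C_\eps}e^{\eps\langle a,z\rangle}\rho+\log\int_{C_{-\eps}}e^{-\eps\langle a,z\rangle}\rho\\
 &=I_\eps(0)+\eps^2\bigl(2\langle a,c\rangle+\Gamma[a]\bigr)+o(\eps^2).
\end{align*}
Put $y=\Gamma\zeta$. Apply the Pr\'ekopa--Leindler inequality to the functions $\rho(z\pm\eps y)\mathbf1_{C_{\pm\eps}}(z)$. Since $\frac12(C_\eps+C_{-\eps})\subset[\frac12(g_\eps+g_{-\eps})]$, it gives, together with \eqref{eq:aleks},
\[
 I_\eps(-Qy)-\eps^2Q[y]\le2\log\int_{[\frac12(g_\eps+g_{-\eps})]}\rho=\eps^2\int_{\partial C}\ddot g(\nu)\rho+o(\eps^2).
\]
Now use $(\xi\pm\eps(\zeta-Qy),Q)$ as competitors in \eqref{eq:H}. The numerator in the statement is at most $I_\eps(\zeta-Qy)-\eps^2\tr(QR)$. The lemma follows, because
\[
 I_\eps(\zeta-Qy)-I_\eps(-Qy)=\eps^2\bigl(2\langle\zeta,c\rangle+\Gamma[\zeta]-2Q[y]\bigr)+o(\eps^2).\qedhere
\]
\end{proof}

Let $K,L$ be convex bodies, and let $\mu_1,\mu_2$ be probability measures of finite entropy on $K$ and $L$. Their means $a,b$ are interior points, and their covariances $A,B$ are positive definite. Put $M=(K-a):(L-b)$ and
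\begin{multline*}
 \D_{K,L}(\mu_1,\mu_2)=H\bigl(K+L-a-b,\fs(A,B)\bigr)+H\bigl(M,\fm(A,B)\bigr)\\
 -\ent(\mu_1)-\ent(\mu_2).
\end{multline*}
This quantity is invariant under linear changes of coordinates. Our aim is to show that it is nonnegative.

For $u,v\in\R^n$ and small $\eps$, define probability measures
\[
 \mu_1^\eps=(1+\eps\langle A^{-1}u,x-a\rangle)\mu_1,\qquad
 \mu_2^\eps=(1+\eps\langle B^{-1}v,x-b\rangle)\mu_2.
\]
The mean of $\mu_1^\eps$ is $a+\eps u$. Since $\mu_1^\eps+\mu_1^{-\eps}=2\mu_1$, its covariance $A_\eps$ and its entropy satisfy
\begin{equation}\label{eq:splitting}
\begin{gathered}
 A_\eps+A_{-\eps}=2(A-\eps^2uu^T),\\
 \ent(\mu_1^\eps)+\ent(\mu_1^{-\eps})-2\ent(\mu_1)=-\eps^2A^{-1}[u]+o(\eps^2).
\end{gathered}
\end{equation}
The same holds for $\mu_2^\eps$. Write
\[
 \Delta(u,v)=\limsup_{\eps\to0}\frac{\D_{K,L}(\mu_1^\eps,\mu_2^\eps)+\D_{K,L}(\mu_1^{-\eps},\mu_2^{-\eps})-2\D_{K,L}(\mu_1,\mu_2)}{\eps^2}.
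\]

\begin{proposition}\label{prop:key}
There are vectors $u_i,v_i$, $1\le i\le2n$, such that
\begin{equation}\label{eq:size}
 \sum_i\bigl(A^{-1}[u_i]+B^{-1}[v_i]\bigr)\le n,\qquad \sum_i(u_iu_i^T+v_iv_i^T)\succeq\tfrac12A\#B,
\end{equation}
and $\sum_i\Delta(u_i,v_i)\le-\mathcal R$. Here, in the normal coordinates \eqref{eq:normal},
\begin{equation}\label{eq:remainder}
 \mathcal R=\int_{\partial M}\frac{2\rho}{h_{K+L-a-b}(\nu)}\sum_{i=1}^n\frac{(\vartheta(\nu)-\theta_i)^2\nu_i^2}{w_i}\ge0,
\end{equation}
where $\vartheta=h_{L-b}/(h_{K-a}+h_{L-b})$, and $\rho$ is the density of Lemma~\ref{lem:H} for $(M,I)$.
\end{proposition}
\begin{proof}
Translate so that $a=b=0$, and use normal coordinates. Let $Q,\rho,\Gamma$ belong to $(M,I)$. By \eqref{eq:kkt}, $\Gamma Q=Q\Gamma=Q$. Put
\begin{gather*}
 D=I-\Gamma\succeq0,\qquad E=\Gamma-\Gamma Q\Gamma=\Gamma-Q,\\
 \omega=1-2\vartheta,\qquad \Omega=I-2\Theta,\qquad N_f=\int_{\partial M}f(\nu)\,z\nu^T\rho.
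\end{gather*}
Then $N_1=I-Q=E+D$ and $4W=I-\Omega^2$.

Under the perturbation $(u,v)$, the body $K+L$ is translated by $-\eps(u+v)$. The body $M$ becomes $[g_\eps]$, where $g_\eps=(h_{K-\eps u}^{-1}+h_{L-\eps v}^{-1})^{-1}$, and
\begin{equation}\label{eq:gdot}
 \dot g(\nu)=-\langle\vartheta^2(u+v)+\omega v,\nu\rangle,\qquad
 \ddot g(\nu)=-\frac{2\langle\vartheta(u+v)-v,\nu\rangle^2}{h_{K+L}(\nu)}.
\end{equation}
By concavity and \eqref{eq:splitting},
\begin{equation}\label{eq:means}
 \fs(A_\eps,B_\eps)+\fs(A_{-\eps},B_{-\eps})\preceq2\,\fs(A-\eps^2uu^T,B-\eps^2vv^T),
\end{equation}
and likewise for $\fm$.

\emph{The first family.} For $1\le i\le n$, take
\[
 t_i=w_i^{-1/2}e_i,\qquad u_i=(1-\theta_i)t_i,\qquad v_i=\theta_it_i.
\]
The two entropies contribute $A^{-1}[u_i]+B^{-1}[v_i]=2w_i$ to $\Delta(u_i,v_i)$. On the right of \eqref{eq:means}, the $i$th diagonal entries of $A$ and $B$ are both multiplied by $1-\eps^2w_i$. So Lemma~\ref{lem:second} applies with $R=t_it_i^T$ for $K+L$, and with $R=w_ie_ie_i^T$ for $M$.

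Let $Q',\Gamma'$ belong to $(K+L,\fs)$, and choose $\zeta=\Gamma'^{-1}t_i$. By \eqref{eq:kkt}, the contribution of $K+L$ is at most
\[
 -Q'[t_i]-(\Gamma'^{-1}-Q')[t_i]=-\Gamma'^{-1}[t_i]\le-\fs^{-1}[t_i]=-w_i.
\]
For $M$, choose $\zeta=w_i^{1/2}e_i$. Its contribution is at most
\[
 w_i(E-Q)_{ii}-2(N_{\vartheta^2}+N_\omega\Theta)_{ii}+\int_{\partial M}\ddot g(\nu)\rho.
\]
The last terms add up to $-\mathcal R$. Using $4\vartheta^2=(1-\omega)^2$ and $2\Theta=I-\Omega$, we obtain
\begin{multline}\label{eq:first}
 \sum_{i\le n}\Delta(u_i,v_i)\le\tr\bigl(W(2E+D)\bigr)-\tfrac12\tr(E+D)\\
 -\tfrac12\tr N_{\omega^2}+\tr(N_\omega\Omega)-\mathcal R.
\end{multline}
Proposition~\ref{prop:boundary} controls $\tr(N_\omega\Gamma\Omega)$ rather than $\tr(N_\omega\Omega)$. The second family supplies the difference.

\emph{The second family.} Choose $v_{n+1},\dots,v_{2n}$ with $\sum_{i>n}v_iv_i^T=\frac12D$, and let $u_i=-v_i$. The entropies contribute $(A^{-1}+B^{-1})[v_i]=\frac12(I+\Omega^2)[v_i]$. By \eqref{eq:means} and monotonicity, Lemma~\ref{lem:second} applies with $R=0$. The body $K+L$ does not move, so its contribution is nonpositive (take $\zeta=0$). For $M$, choose $\zeta=\Omega v_i$ and discard $\ddot g\le0$. Its contribution is at most $E[\Omega v_i]-2\langle\Omega v_i,N_\omega v_i\rangle$. Therefore
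\begin{equation}\label{eq:secondfamily}
 \sum_{i>n}\Delta(u_i,v_i)\le\tfrac14\tr\bigl(D(I+\Omega^2)\bigr)+\tfrac12\tr(E\Omega D\Omega)-\tr(N_\omega D\Omega).
\end{equation}

Add \eqref{eq:first} and \eqref{eq:secondfamily}. By Proposition~\ref{prop:boundary}, the terms containing $N_\omega$ and $N_{\omega^2}$ give
\[
 \tr(N_\omega\Gamma\Omega)-\tfrac12\tr N_{\omega^2}\le\tfrac12\tr(E\Omega\Gamma\Omega).
\]
As $\Gamma+D=I$, it follows that
\[
 \mathcal R+\sum_{i=1}^{2n}\Delta(u_i,v_i)\le\tr\Bigl((2E+D)\bigl(W-\tfrac14(I-\Omega^2)\bigr)\Bigr)=0.
\]

The first sum in \eqref{eq:size} equals $2\tr W+\frac14\tr(D(I+\Omega^2))\le n$. In the second sum, the first family alone gives $W^{-1}-2I\succeq\frac12W^{-1}=\frac12A\#B$. Both statements in \eqref{eq:size} are independent of the coordinates.
\end{proof}

\begin{proposition}\label{prop:entropy}
For all $K,L,\mu_1,\mu_2$ as above, $\D_{K,L}(\mu_1,\mu_2)\ge0$.
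\end{proposition}
\begin{proof}
Fix $r>0$. We consider $\D=\D_{K+rB^n,\,L+rB^n}$, but only on pairs of measures carried by $K$ and $L$. Both bodies appearing in $\D$ then contain $\frac r2B^n$. Since $H$ is continuous, it suffices to show that $\D\ge0$ for every $r$.

Fix $\kappa>0$ and a bounded random vector $Z$ with mean zero, covariance $I$ and $d(Z)\le\kappa$, for example a truncated and rescaled Gaussian vector. The matrices $\fs$ and $\fm$ are uniformly bounded. So \eqref{eq:gibbs} applies to $c\,\fs^{1/2}Z$ and $c\,\fm^{1/2}Z$ for a fixed small $c>0$. Together with \eqref{eq:det} and $d(\mu_i)\ge0$, this shows that $\D$ is bounded below.

For $\eta>0$, consider
\[
 \Phi=\D+\eta\tr(A+B)-\eta^2\bigl(\ent(\mu_1)+\ent(\mu_2)\bigr).
\]
The entropies are at most $\log V(K)$ and $\log V(L)$. Along a minimizing sequence they are therefore also bounded below. By weak compactness, upper semicontinuity of $\ent$ and continuity of $H$, the functional $\Phi$ attains its minimum.

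At a minimizer, all second differences of $\Phi$ along $(\mu_1^\eps,\mu_2^\eps)$ are nonnegative. Sum them over the vectors of Proposition~\ref{prop:key}. By \eqref{eq:splitting} and \eqref{eq:size},
\[
 0\le-\eta\tr(A\#B)+n\eta^2,\qquad\text{so}\qquad\tr(A\#B)\le n\eta.
\]
If $\eta$ is small in terms of $r$ and $Z$, it follows that $Z_1=(2A\#B)^{1/2}Z$ and $Z_2=\fm^{1/2}Z$ take values in $\frac r2B^n$.

Let $X$ and $Y$ have the minimizing laws, with $X,Y,Z$ independent. The vector $X+Y+Z_1-a-b$ has mean zero and covariance $\fs$, and lies in $K+L+2rB^n-a-b$. Apply \eqref{eq:gibbs} to it and to $Z_2$. By \eqref{eq:det} and \eqref{eq:dpi}, at the minimizer,
\[
 \D\ge d(X)+d(Y)-d(X+Y+Z_1)-d(Z_2)\ge-2\kappa.
\]
Thus $\Phi\ge-2\kappa-\eta^2\log(V(K)V(L))$ for every pair of measures. Let $\eta\to0$ and then $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorems~\ref{thm:main} and~\ref{thm:psi}]
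Let $\mu_1,\mu_2$ have the exponential densities that realize $\Psi(K)$ and $\Psi(L)$. Their means are zero. By Proposition~\ref{prop:entropy} and \eqref{eq:gibbs},
\begin{equation}\label{eq:chain}
 0\le\D_{K,L}(\mu_1,\mu_2)\le\log\frac{\Psi(K+L)\Psi(K:L)}{\Psi(K)\Psi(L)}.
\end{equation}
This is \eqref{eq:psi}. Since $\Psi\le V$, with equality for centered bodies, \eqref{eq:main} follows.
\end{proof}

\section{Equality cases}\label{sec:equality}

\begin{proof}[Completion of Theorems~\ref{thm:main} and~\ref{thm:psi}]
Suppose that \eqref{eq:split} holds. All constructions commute with linear maps, so we may take the $F_j$ orthogonal. If $f$ is continuous, positive and $1$-homogeneous on $(0,\infty)^2$, the constraints with normals in the $F_j$ give
\begin{equation}\label{eq:upper}
 [f(h_K,h_L)]\subset\sum_jf(1,c_j)K_j.
\end{equation}
So the left sides of \eqref{eq:main} and \eqref{eq:psi} do not exceed the right sides, and equality holds.

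Conversely, equality in \eqref{eq:main} implies equality in \eqref{eq:psi}, so assume the latter. By \eqref{eq:chain} and Proposition~\ref{prop:entropy}, the pair $(\mu_1,\mu_2)$ used in \eqref{eq:chain} minimizes $\D_{K,L}$. Hence $\Delta(u,v)\ge0$ for all $u,v$, and $\mathcal R=0$.

Use normal coordinates, and let $F_1,\dots,F_m$ be the eigenspaces of $\Theta$. By \eqref{eq:remainder} and continuity,
\[
 \Theta\nu=\vartheta(\nu)\nu\qquad\text{for every }\nu\in\supp S_M,
\]
where $M=K:L$. Thus $\supp S_M\subset\bigcup_jF_j$. As in \cite{Lu}, this makes $M$ the direct sum of its projections $M_j$ onto the $F_j$, since $M$ is cut out by the halfspaces with normals in $\supp S_M$. On this support $h_M=\vartheta h_K=(1-\vartheta)h_L$, and therefore
\[
 K':=\Theta K\subset M,\qquad L':=(I-\Theta)L\subset M.
\]
Put $S'=W(K+L)=(I-\Theta)K'+\Theta L'$. Equality in \eqref{eq:psi} reads
\begin{equation}\label{eq:ratio}
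 \frac{\Psi(S')}{\Psi(M)}=\frac{\Psi(K')\Psi(L')}{\Psi(M)^2}=:\alpha\le1.
\end{equation}

Let $\mu$ be the probability measure with density $e^{\langle\xi_M,x\rangle}\mathbf1_M/\Psi(M)$, where $\xi_M$ realizes $\Psi(M)$. It is a product of log-concave measures on the $F_j$. Put $\kappa=\max_i\max(\theta_i,1-\theta_i)<1$. For nonnegative Borel functions $f_0,f_1,f_2$ with $f_0((I-\Theta)x+\Theta y)\ge(f_1(x)f_2(y))^\kappa$ for all $x,y$, we have
\[
 \int f_0\dd\mu\ge\Bigl(\int f_1\dd\mu\int f_2\dd\mu\Bigr)^\kappa.
\]
Indeed, on one eigenspace, with eigenvalue $\theta$, this follows from the Pr\'ekopa--Leindler inequality for $f_1^{\kappa/(1-\theta)}$ and $f_2^{\kappa/\theta}$, followed by Jensen's inequality. The general case follows by integrating over one eigenspace at a time.

Let $\xi_M+\xi$ realize $\Psi(S')$, and take
\[
 f_0=\mathbf1_{S'}e^{\langle\xi,\cdot\rangle},\qquad
 f_1=\mathbf1_{K'}e^{\langle(I-\Theta)\xi,\cdot\rangle/\kappa},\qquad
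 f_2=\mathbf1_{L'}e^{\langle\Theta\xi,\cdot\rangle/\kappa}.
\]
By \eqref{eq:ratio} we get $\alpha\ge\alpha^\kappa$, so $\alpha=1$. Since $\Psi$ is strictly increasing, $K'=L'=M$. Thus $K=\Theta^{-1}M$ and $L=(I-\Theta)^{-1}M$, which is \eqref{eq:split}.
\end{proof}

\section{Negative exponents and cone volume rigidity}\label{sec:cors}

We first recover from Theorem~\ref{thm:psi} the concavity theorem of \cite{LSX}, which contains \eqref{eq:logbm}. A similar iteration, with the polar harmonic mean, is used in \cite{MR}.

\begin{lemma}\label{lem:concave}
The functional $f\mapsto\log\Psi([e^f])$ is concave on $C(\Sph)$.
\end{lemma}
\begin{proof}
Let $K_0=[e^f]$ and $L_0=[e^g]$, and define $K_{j+1}=\frac12(K_j+L_j)$ and $L_{j+1}=2(K_j:L_j)$. The product $\Psi(K_j)\Psi(L_j)$ is nondecreasing by \eqref{eq:psi}, and $h_{K_j}h_{L_j}$ is nonincreasing. For $j\ge1$ we have $L_j\subset L_{j+1}\subset K_{j+1}\subset K_j$ and $h_{K_{j+1}}-h_{L_{j+1}}\le\frac12(h_{K_j}-h_{L_j})$. So both sequences tend to one body, which is contained in $[e^{(f+g)/2}]$. This proves midpoint concavity, and the functional is continuous.
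\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
There is a probability measure $\varpi$ on $(0,\infty)$ such that
\begin{equation}\label{eq:stieltjes}
 \frac1p\log\bigl(\lambda+(1-\lambda)z^p\bigr)=\int\log\frac{1+sz}{1+s}\dd\varpi(s),\qquad z\in\mathbb C\setminus(-\infty,0].
\end{equation}
To see this, put $c=\lambda/(1-\lambda)$. For $p=1$, take the point mass at $1/c$. For $p<1$, Stieltjes inversion gives
\[
 \frac{z^p}{c+z^p}=\int\frac{sz}{1+sz}\dd\varpi(s),\qquad
 \dd\varpi=\frac{\sin\pi p}{\pi}\,\frac{c\,s^{p-1}\dd s}{1+2cs^p\cos\pi p+c^2s^{2p}}.
\]
Letting $z\to\infty$ shows that $\varpi$ has mass one, and integrating against $\dd z/z$ from $1$ gives \eqref{eq:stieltjes}.

Put $g_s=(h_K+sh_L)/(1+s)$ and $g=(\lambda h_K^p+(1-\lambda)h_L^p)^{1/p}$. Then $\log g=\int\log g_s\dd\varpi$, and the two bodies in \eqref{eq:pair} are $[h_Kh_L/g]$ and $[g]$. Theorem~\ref{thm:psi} for $K$ and $sL$ gives
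\begin{equation}\label{eq:scaled}
 \Psi([h_Kh_L/g_s])\,\Psi([g_s])\ge V(K)V(L).
\end{equation}
By Lemma~\ref{lem:concave}, Jensen's inequality and \eqref{eq:scaled},
\begin{align*}
 \log V([h_Kh_L/g])&\ge\int\log\Psi([h_Kh_L/g_s])\dd\varpi\\
 &\ge\log\bigl(V(K)V(L)\bigr)-\int\log\Psi([g_s])\dd\varpi.
\end{align*}
By Lemma~\ref{lem:concave} again, the last integral is at most $\log V([g])$. This proves \eqref{eq:pair}. By \eqref{eq:stieltjes}, it is also at most
\[
 \int\log V\Bigl(\frac{K+sL}{1+s}\Bigr)\dd\varpi=\log V(K)+\frac1p\sum_j\log\bigl|\lambda+(1-\lambda)r_j^p\bigr|.
\]
Since $V(L)=V(K)\prod_j|r_j|$, this proves \eqref{eq:roots}.

Equality in either inequality forces equality in \eqref{eq:scaled} for some $s$, and hence \eqref{eq:split}. Conversely, under \eqref{eq:split} the $r_j$ are the numbers $c_j$, with multiplicities $\dim F_j$, and \eqref{eq:upper} gives equality in both.
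\end{proof}

\begin{remark}\label{rem:sharp}
Let $p>1$, and let $K,L$ be centered coordinate boxes that are not dilates. By the strict triangle inequality in $\ell_p^2$, the constraint with normal $(1,\dots,1)$ makes \eqref{eq:upper} strict for the $L_p$ combination. Together with \eqref{eq:upper} for the $L_{-p}$ combination, this shows that \eqref{eq:pair} fails.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
We pass to higher dimensions, in the spirit of Saroglou's transfer theorem \cite{Saroglou16}. Write the density as $e^{-U}$, where we may take $U$ even, convex and lower semicontinuous, with $U(0)=0$. For an origin-symmetric convex body $C$, put
\[
 C^{(N)}=\{(x,y)\in C\times\R^N:|y|\le1-U(x)/N\}.
\]
This is an origin-symmetric convex body, and $V(C^{(N)})/V(B^N)\to\int_Ce^{-U}$.

Let $f$ be a power mean and $M=[f(h_K,h_L)]$. The corresponding combination of $K^{(N)}$ and $L^{(N)}$ lies in $M\times\R^N$. It also lies in the convex hull of $K^{(N)}\cup L^{(N)}$, and hence in $M^{(N)}$. Apply \eqref{eq:pair} in $\R^{n+N}$ and let $N\to\infty$.
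\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gage}]
For $t>0$, Theorem~\ref{thm:main} applied to $K/t$ and $L$ gives
\[
 V(K+tL)\,V\Bigl(\Bigl[\frac{h_L}{1+th_L/h_K}\Bigr]\Bigr)\ge V(K)V(L).
\]
The two sides agree at $t=0$. Differentiate there, using \eqref{eq:aleks}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $x_0$ be the centroid of $L$, and put $q=1-p$. In case (ii), set $K=\frac12(L-L)$. In both cases, define
\[
 r=\frac{h_L}{h_K},\qquad f=\frac{h_{L-x_0}}{h_K}>0,\qquad \dd\sigma=\frac1nh_K\dd S_L.
\]
Surface area measures have barycenter zero, so $\int f\dd\sigma=\int r\dd\sigma=V(L)$ and $\int f\dd V_K=\int r\dd V_K$. Corollary~\ref{cor:gage} for $K$ and $L-x_0$ becomes
\begin{equation}\label{eq:f}
 \int f^2\dd\sigma\le\frac{V(L)}{V(K)}\int f\dd V_K.
\end{equation}
Note that $x_0=0$ as soon as $f=r$ holds $\sigma$-almost everywhere, because $\supp S_L$ spans $\R^n$.

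(i) The hypothesis says that $\dd V_K=r^q\dd\sigma$. With $g=r^qV(L)/V(K)$, inequality \eqref{eq:f} reads $\int f^2\dd\sigma\le\int fg\dd\sigma$. Chebyshev's inequality
\begin{equation}\label{eq:cheb}
 \int r^q\dd V_K\int r^p\dd V_K\le V(K)\int r\dd V_K
\end{equation}
reads $\int g^2\dd\sigma\le\int fg\dd\sigma$. Adding the two gives $\int(f-g)^2\dd\sigma\le0$. So $f=g$ almost everywhere, and \eqref{eq:cheb} is an equality.

If $p=0$, then $V(L)=V(K)$ and $f=g=r$, so $L$ is centered. By \cite[Theorem 1.3]{LSX}, two centered bodies with the same normalized cone volume measure satisfy \eqref{eq:split}. Equality of the volumes gives $\prod_jc_j^{\dim F_j}=1$.

If $p>0$, then $r>0$ holds $\sigma$-almost everywhere, since $g=f>0$. Equality in \eqref{eq:cheb} makes $r$, and hence $f$, constant almost everywhere. The two constants agree, so $L$ is centered. Moreover $S_L$ is a multiple of $S_K$, and Minkowski's uniqueness theorem gives $L=tK$. The hypothesis then forces $t^{n-p}=1$.

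(ii) Put $g=2r^q/(r^q+(2-r)^q)$. Each of the functions $\varphi=f,r,g$ satisfies $\varphi(u)+\varphi(-u)=2$, and the measures $V_K$ and $g\,\sigma$ are even. Hence $\int f\dd V_K=V(K)$, and $\int\varphi g\dd\sigma=\int g\dd\sigma$ for all three functions. With \eqref{eq:f},
\[
 \int(f-g)^2\dd\sigma=\int(f^2-g)\dd\sigma\le\int(r-g)\dd\sigma=\int(r-g)(1-g)\dd\sigma.
\]
Since $0<q\le1$, the value of $g$ lies between $1$ and $r$, and $g=1$ only where $r=1$. The last integrand is therefore nonpositive, and vanishes only where $g=r$. Thus $f=g=r$ almost everywhere, and $L$ is centered.

Now apply (i) to the pair $L,-L$. If $p>0$, then $L=-L$. If $p=0$, then $L$ is a direct sum of bodies $L_j$ with $-L_j=c_jL_j$. Comparing volumes gives $c_j=1$, and again $L=-L$.
\end{proof}

\end{document}
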